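\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}
\usepackage{fullpage}

\newtheorem{mainthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\def\bC{\mathbb{C}}
\def\bR{\mathbb{R}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cJ{\mathcal{J}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\def\cT{\mathcal{T}}
\def\cY{\mathcal{Y}}
\def\bp{\mathbf{p}}
\def\bq{\mathbf{q}}
\def\ba{\mathbf{a}}
\def\la{\langle}
\def\ra{\rangle}
\def\eps{\varepsilon}
\def\pt{\partial_t}
\newcommand{\eee}{\mathrm{e}}
\newcommand{\ud}{\,\mathrm{d}}
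\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\NL}{\operatorname{NL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spn}{\operatorname{span}}

\title{Construction of bubble towers \\ for the energy-critical NLS in dimensions $N\geq 6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every dimension $N\geq 6$ and every $J\geq 2$, we construct a radial solution of the focusing energy-critical Schr\"odinger equation which decomposes as $t\to-\infty$, without radiation, into $J$ ground states at separated scales. Consecutive phases differ by $\pi/2$. The scales are iterated exponentials if $N=6$ and explicit powers of $|t|$ if $N\geq 7$.

Only the case $J=2$ was known. The proof uses the right angles between the bubbles to keep the solution away from zero, the only point where the nonlinearity is not smooth. This allows an approximation of infinite order. In dimension six the bubbles are added one at a time, which is possible because each new bubble evolves faster than any instability of the solution carrying it.
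\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}
This paper deals with radial solutions of the focusing energy-critical Schr\"odinger equation
\begin{equation}\label{eq:nls}
i\pt u+\Delta u+f(u)=0,\qquad f(u):=|u|^{p-1}u,\qquad p:=\frac{N+2}{N-2},\qquad x\in\bR^N,
\end{equation}
for $N\geq 6$. The flow conserves the $L^2$ norm and the energy
\[
E(u):=\int_{\bR^N}\Big(\frac12|\nabla u|^2-\frac1{p+1}|u|^{p+1}\Big)\ud x.
\]
Set $D:=\frac{N-2}2$ and $h_\lambda(x):=\lambda^{-D}h(x/\lambda)$. The map $u(t)\mapsto \eee^{i\theta}u(t/\lambda^2)_\lambda$ preserves both \eqref{eq:nls} and $E$. Applied to the Aubin--Talenti function
\[
W(x):=\Big(1+\frac{|x|^2}{N(N-2)}\Big)^{-D},
\]
it gives the stationary solutions $\eee^{i\theta}W_\lambda$, known as ground states or \emph{bubbles}.

The dynamics below the energy of $W$ was determined by Kenig and Merle \cite{KM} and by Killip and Visan \cite{KV}. The radial dynamics at the energy of $W$ was determined by Duyckaerts and Merle \cite{DM} and by Li and Zhang \cite{LZ}. At higher energies, the Soliton Resolution Conjecture says that a bounded radial solution splits into radiation and finitely many bubbles at separated scales. It is open for \eqref{eq:nls}, and it does not say how many bubbles can occur. Solutions with two bubbles were constructed by Jendrej \cite{J} for $N\geq7$ and by Jendrej, Li and Xu \cite{JLX} for $N=6$. To our knowledge, no solution with three or more concentric bubbles was known in any dimension.

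Towers of arbitrary height are known for several related equations. For the critical heat equation they were constructed by del Pino, Musso and Wei \cite{dPMW} and classified by K.~Kim and Merle \cite{KiMe} when $N\geq7$. Jeong and T.~Kim \cite{JeKi} did both for $N=6$, where the rates are iterated exponentials, and T.~Kim \cite{Ki} excluded towers for $N\leq5$. For $k$-equivariant wave maps, Krieger and Palacios \cite{KP}, extending work of Jendrej and Krieger \cite{JK}, constructed finite-time towers with $k=2$. Infinite-time towers with $k\geq3$ are due to Hwang and K.~Kim \cite{HK} for wave maps and to Yin \cite{Y} for Schr\"odinger maps. Both \cite{HK} and \cite{Y} leave open the borderline case $k=2$, which is the analogue of $N=6$.

\subsection{Main results}
Let $\kappa:=\int W^p\big/\int W^2$. For $N\geq 7$ we define
\begin{equation}\label{eq:gamma}
\gamma_j:=\frac12\Big(\Big(\frac{N-2}{N-6}\Big)^{j-1}-1\Big),\qquad c_1:=1,\qquad c_j:=\big(\kappa^{-1}\gamma_j\,c_{j-1}^D\big)^{\frac1{D-2}}\quad(j\geq2).
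\end{equation}

\begin{mainthm}\label{thm:main}
Let $N\geq6$ and $J\geq2$. There is a smooth radial solution $u\in C((-\infty,T_0];H^1(\bR^N))$ of \eqref{eq:nls} such that
\begin{equation}\label{eq:main}
\lim_{t\to-\infty}\Big\|u(t)-\sum_{j=1}^J i^{\,j-1}\,W_{\lambda_j^*(t)}\Big\|_{H^1}=0,
\end{equation}
where $\lambda_1^*=1$ and the other scales are as follows.
\begin{enumerate}[(i)]
\item If $N=6$, then $\lambda_2^*(t)=\eee^{-|t|}$ and
\begin{equation}\label{eq:rates6}
\lambda_j^*(t)=\exp\Big(-\Big(\frac12+o(1)\Big)\frac{\lambda_{j-2}^*(t)^2}{\lambda_{j-1}^*(t)^2}\Big)\qquad\text{for }3\leq j\leq J.
\end{equation}
For $J=2$, the norm in \eqref{eq:main} is $O(\eee^{-(1-\eta)|t|})$ for every $\eta>0$.
\item If $N\geq7$, then $\lambda_j^*(t)=c_j|t|^{-\gamma_j}$.
\end{enumerate}
\end{mainthm}

\begin{remark}
For $N=6$ and $J=2$, the solution $-iu$ has the asymptotics of \cite[Theorem 1]{JLX}, where the error bound is $O(\eee^{-|t|/2})$ in $\dot H^1$. The next scale is $\lambda_3^*=\exp(-(\frac12+o(1))\eee^{2|t|})$, and each further bubble adds one exponential.
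\end{remark}

\begin{remark}
The towers are pure: $E(u)=JE(W)$ and $\|u(t)\|_{L^2}=\|W\|_{L^2}$. They also satisfy $|u(t,x)|\gtrsim W(x)$. The solution $\overline{u(-t)}$ is a tower in the positive time direction.
\end{remark}

\begin{remark}
The range $N\geq6$ is expected to be optimal for pure towers in infinite time; see \cite{JLX} and Appendix~\ref{app}. We do not prove non-existence for $N\leq 5$, nor that the right angles are necessary.
\end{remark}

\subsection{Outline of the proof}
In \cite{J,JLX} the remainder is controlled through the conservation of energy. For $J\geq3$ this only bounds it in terms of the interaction of the two largest bubbles, which is far too weak to follow the smaller ones. We use instead an approximate solution of infinite order followed by a contraction argument, a scheme familiar from \cite{KST,DM}. Three points need attention.

First, $f$ is not $C^2$ at the origin. However, at each point only two consecutive bubbles matter, and they are orthogonal in $\bC$. Hence the tower has no zeros, and the equation can be differentiated in time indefinitely. Pointwise lower bounds were used to deal with rough nonlinearities by Cazenave and Naumkin \cite{CN}.

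Second, for $N=6$ each scale is smaller than every power of the previous one. We therefore attach each new bubble to an \emph{exact} solution $v$ containing the previous ones. Such an induction, with alternating inner and outer corrections, appears for wave maps in \cite{JK,KP}. In our problem $v$ is linearly unstable, on the same time scale on which the new scale $\lambda$ evolves, so the constants matter. Perturbations of $v$ grow in $L^2$ at rate at most $\frac12\|v(t)\|_{L^\infty}$. The new bubble acts on $v$ through a source of size $\lambda^2$, which grows at rate $2|v(t,0)|$. A tower is essentially largest at the origin, so the second rate is the larger one, and $v$ need not be modulated at all.

Third, the linearized flow must grow at most like a fixed power of the smallest scale. For $N\geq7$ this requires correcting the kernel of each bubble in the regions between the bubbles. For $N=6$, the fact that $W\notin\dot H^{-1}$, emphasized in \cite{JLX}, causes a logarithmic loss. We remove it with an energy-virial functional of the type introduced by Rapha\"el and Szeftel \cite{RS}; virial corrections are also central in \cite{J,JLX}.

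Section~\ref{sec:prelim} contains the linear tools, and Section~\ref{sec:mod} constructs the approximate solution. Section~\ref{sec:energy} studies the linearized flow around it. Theorem~\ref{thm:main} is proved in Section~\ref{sec:fixed}.

\subsection{Notation}
Functions are radial, $r:=|x|$ and $\la r\ra:=(1+r^2)^{1/2}$. Function spaces are real vector spaces, with $\la g,h\ra:=\Re\int\bar gh$. We write $\Lambda:=D+x\cdot\nabla$. We fix a smooth radial cut-off $0\leq\chi\leq 1$, equal to $1$ for $r\leq1$ and to $0$ for $r\geq2$. Note that $1<p\leq2$. The differential of $f$ is the symmetric $\bR$-linear map
\begin{equation}\label{eq:fprime}
f'(z)h=\tfrac{p+1}2|z|^{p-1}h+\tfrac{p-1}2|z|^{p-3}z^2\bar h,\qquad f'(0)=0.
\end{equation}
We set
\[
P(U):=i\pt U+\Delta U+f(U),\qquad L_U:=-\Delta-f'(U),\qquad \cL_U:=i\pt-L_U.
\]
Estimates are meant for $t$ sufficiently negative, and $o(1)$ refers to $t\to-\infty$. The letter $c$ denotes positive exponents which depend only on $N$ and $J$ and may decrease from line to line.

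\section{Variational and dispersive estimates}\label{sec:prelim}

\subsection{Linearization near a ground state}
For real $h_1,h_2$ we have $L_W(h_1+ih_2)=L^+h_1+iL^-h_2$, where $L^+:=-\Delta-pW^{p-1}$ and $L^-:=-\Delta-W^{p-1}$. We use the following known facts; see \cite{DM,LZ} and Section 2 of \cite{J,JLX}. On radial functions in $\dot H^1$, the form $L^-$ is non-negative with kernel $\spn(W)$, and $L^+$ has Morse index one and kernel $\spn(\Lambda W)$. There are $\nu>0$ and non-zero real radial Schwartz functions $\cY^{(1)},\cY^{(2)}$ with
\[
L^+\cY^{(1)}=-\nu\cY^{(2)},\qquad L^-\cY^{(2)}=\nu\cY^{(1)}.
\]
For $Q=\eee^{i\theta}W_\lambda$ put $\alpha_Q^\pm:=\lambda^{-2}\eee^{i\theta}(\cY^{(2)}\pm i\cY^{(1)})_\lambda$. Then $\ker L_Q=\spn(\Lambda Q,iQ)$ and
\begin{equation}\label{eq:eigen}
\la\alpha_Q^\pm,-iL_Qg\ra=\pm\nu\lambda^{-2}\la\alpha_Q^\pm,g\ra .
\end{equation}
In particular, $\alpha_Q^\pm$ are orthogonal to $\ker L_Q$. Since $\la W,\Lambda W\ra=-\|W\|_{L^2}^2$, we also have
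\begin{equation}\label{eq:nondeg}
\lambda^{-2}\big(|\la Q,\Xi\ra|+|\la i\Lambda Q,\Xi\ra|\big)\sim\|\Xi\|_{\dot H^1}\qquad\text{for }\Xi\in\ker L_Q.
\end{equation}

\begin{lemma}\label{lem:coer}
There is $C>0$ such that for every bubble $Q$ and every $g\in\dot H^1$,
\[
\la L_Qg,g\ra+C\la\alpha_Q^+,g\ra^2+C\la\alpha_Q^-,g\ra^2\gtrsim\dist_{\dot H^1}(g,\ker L_Q)^2 .
\]
\end{lemma}

\begin{proof}
We may take $Q=W$. We have $\la L^+\cY^{(1)},\cY^{(1)}\ra=-\la L^-\cY^{(2)},\cY^{(2)}\ra<0$. Hence $L^+$ is non-negative, with null space $\spn(\Lambda W)$, on the $L^+$-orthogonal complement of $\cY^{(1)}$. This complement is $\{h:\la\cY^{(2)},h\ra=0\}$. The forms $L^\pm$ are compact perturbations of $\|\cdot\|_{\dot H^1}^2$, so non-negativity implies coercivity modulo the null space.
\end{proof}

\subsection{The free flow with a slowly varying source}
For $F\in L^1((-\infty,T];L^2)$, let
\[
\cG F(t):=-i\int_0^\infty\eee^{is\Delta}F(t-s)\ud s .
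\]
This is the solution of $(i\pt+\Delta)h=F$ which tends to $0$ in $L^2$ as $t\to-\infty$. On sources that are regular in time, $\cG$ behaves like a Newtonian potential.

\begin{lemma}\label{lem:free}
Let $b\geq0$ and $\ell>0$, and let $n>D+b$ be an integer. Fix $t$ and set
\[
\mathsf G_{b,\ell}(x):=|x|^{2-N}\Big(1+\frac{|x|^2}{\ell^2}\Big)^{-b},\qquad
F^*(y):=\max_{k\leq n}\,\sup_{s>0}\Big(1+\frac s{\ell^2}\Big)^bs^k|\pt^kF(t-s,y)| .
\]
Then $|\cG F(t)|\lesssim\mathsf G_{b,\ell}*F^*$, with a constant depending only on $N,b,n$.
\end{lemma}

\begin{proof}
It suffices to prove the bound with $\eee^{is\Delta}$ replaced by $\eee^{zs\Delta}$, $z=i+\eta$, uniformly in $\eta\in(0,1)$. Insert the heat kernel, integrate first in $s$, and substitute $s=\varrho^2/\xi$, where $\varrho=|x-y|$. Up to a bounded factor, the $s$-integral equals
\[
\varrho^{2-N}\int_0^\infty\xi^{D-1}\eee^{-\xi/(4z)}A(\xi)\ud\xi,\qquad A(\xi):=F(t-\varrho^2/\xi,y).
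\]
For $k\leq n$ we have $|\xi^kA^{(k)}(\xi)|\lesssim\la\xi\ra^b(1+\varrho^2/\ell^2)^{-b}F^*(y)$. Split the integral with $\chi(\xi)$. The part near $0$ is bounded directly. In the other part we integrate by parts $n$ times, which leaves the integrable power $\xi^{D-1+b-n}$.
\end{proof}

We will pass from $L^2$ bounds to pointwise bounds in finitely many steps. For integers $n\geq0$ let $1/q_n:=(\frac12-\frac n{2N})_+$ and $s_n:=\min((n-N)_+,N-2)$. Define
\[
Z_n:=L^2\cap\la r\ra^{-s_n}L^{q_n},\qquad Z_n':=L^2\cap\la r\ra^{-s_{n+1}}L^{q_n},\qquad n_0:=3N,\qquad n_1:=2N-2 .
\]
Thus $Z_0=L^2$, $Z_{n_1}=Z_{n_1}'=WL^\infty$, $W\in Z_n'$ and $W^{p-1}Z_n\subset Z_n'$. By Young's inequality, convolution with $\mathsf G_{N,1}$ maps $Z_n'$ to $Z_{n+1}$. Lemma~\ref{lem:free} and the embedding $W^{1,1}\subset L^\infty$ in the variable $s$ give
\begin{equation}\label{eq:ladder}
\|\cG F(t)\|_{Z_{n+1}}\lesssim\sum_{k\leq n_0}\int_0^\infty\la s\ra^{n_0}\|\pt^kF(t-s)\|_{Z_n'}\ud s .
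\end{equation}
Gradients will be recovered from the interior estimate
\begin{equation}\label{eq:interior}
|\nabla h(x)|\lesssim\|h\|_{L^\infty(B(x,1))}+\|\Delta h\|_{L^\infty(B(x,1))}.
\end{equation}

\section{Modulation Analysis}\label{sec:mod}

\subsection{Reference parameters and symbol classes}

\begin{definition}\label{def:adm}
Let $N=6$. A smooth radial solution $v$ of \eqref{eq:nls} on $(-\infty,T]$ is \emph{admissible} if, with $m(t):=|v(t,0)|$,
\begin{enumerate}[label=(A\arabic*)]
\item $m\gtrsim1$ and $|\pt v(t,0)|=o(m^2)$;
\item $\|v(t)\|_{L^\infty}\leq2m$ and $\|\pt v(t)\|_{L^3}\lesssim m$;
\item $|v|\gtrsim W$, and $|\pt^kv|\lesssim_km^2W$ for every $k\geq0$.
\end{enumerate}
\end{definition}

We look for a solution close to $v+\sum_{j\in\cJ}Q_j$, where $Q_j:=\eee^{i\theta_j(t)}W_{\lambda_j(t)}$, in two situations at once.
\begin{itemize}
\item If $N\geq7$, then $v:=0$, $\cJ:=\{1,\dots,J\}$ and $m(t):=1/|t|$.
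\item If $N=6$, then $v$ is a given admissible solution, $\cJ:=\{1\}$ and $m(t):=|v(t,0)|$.
\end{itemize}
Put $Q_0:=v$, $z_j(t):=Q_{j-1}(t,0)$ and $\bp:=(\theta_j,\log\lambda_j)_{j\in\cJ}$. The formal modulation system is $\cO(\bp)=0$, where
\begin{equation}\label{eq:ode}
\cO_j(\bp):=\Big(\theta_j'-D\kappa\lambda_j^{D-2}\Re(z_j\eee^{-i\theta_j}),\ \ \frac{\lambda_j'}{\lambda_j}+\kappa\lambda_j^{D-2}\Im(z_j\eee^{-i\theta_j})\Big).
\end{equation}
By Lemma~\ref{lem:ref} it has a solution $\bar\bp=(\zeta_j,\log\mu_j)_{j\in\cJ}$ with
\begin{equation}\label{eq:ref}
\begin{aligned}
&\zeta_j=(j-1)\tfrac\pi2,&&\mu_j=c_j|t|^{-\gamma_j}&&\text{if }N\geq7,\\
&\zeta_1=\arg v(t,0)+\tfrac\pi2+o(1),\quad&&\mu_1'/\mu_1=(1+o(1))m\quad&&\text{if }N=6 .
\end{aligned}
\end{equation}
Our small parameter is $\eps:=1/|t|$ if $N\geq7$, and $\eps:=\mu_1$ if $N=6$. In both cases $\eps'/\eps=(1+o(1))m$ and $|\bar\bp'|\lesssim m$. If $N=6$, then (A1) gives $m'/m=o(\eps'/\eps)$, so that
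\begin{equation}\label{eq:msmall}
1\lesssim m\lesssim_\eta\eps^{-\eta}\quad\text{for all }\eta>0\qquad(N=6).
\end{equation}

Given a weight $w(t,x)\geq0$, we write $F\in S(w)$ if $F$ is defined for $t$ sufficiently negative, all its time derivatives are continuous, and
\[
|\pt^kF|\lesssim_{k,\eta}\eps^{-\eta}m^kw\qquad\text{for all }k\geq0\text{ and }\eta>0 .
\]
We also use this notation on subsets of space-time. Clearly $S(w)S(w')\subset S(ww')$. If $h$ is smooth and homogeneous of degree $q$ on $\bC\setminus\{0\}$, the chain rule gives
\begin{equation}\label{eq:comp}
F\in S(w)\ \text{ and }\ |F|\sim w\quad\Longrightarrow\quad h(F)\in S(w^q).
\end{equation}
If $N=6$, then by \eqref{eq:msmall} powers of $m$ do not change the classes. In this case $v\in S(W)=S(|v|)$, and \eqref{eq:nls} and \eqref{eq:interior} give
\begin{equation}\label{eq:vflat}
v-z_1\in S(r).
\end{equation}
In both cases, differentiating $\cO(\bar\bp)=0$ gives $\bar\bp'\in S(m)$.

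\subsection{The weights}
Let $w_0:=|v|$, $w_j:=W_{\mu_j}$ for $j\in\cJ$, and $\omega:=w_0+\sum_{j\in\cJ}w_j$. Let $r_1:=\mu_1$. For $j\geq2$ let $r_j:=\sqrt{\mu_j\mu_{j-1}}$ and $\rho_j:=\mu_j/\mu_{j-1}$. We put $m_j:=m$, except that $m_1:=m\mu_2$ if $N\geq7$. Errors will be measured by $\sigma:=\sum_{j\in\cJ}\sigma_j$ and corrections by $\Gamma:=\sum_{j\in\cJ}\Gamma_j$, where
\[
\sigma_j:=m_j\mu_j^{-D}\la r/\mu_j\ra^{-4}\la r/r_j\ra^{6-N},\qquad\Gamma_j:=\min(r^2+\mu_j^2,\,m^{-1})\,\sigma_j .
\]
Directly from the definitions,
\begin{equation}\label{eq:w0}
\sigma_1\sim m_1w_1,\qquad m_jw_j\lesssim\sigma_j,\qquad(m+w_j^{p-1})\Gamma_j\lesssim\sigma_j,\qquad\int\sigma_jw_j\ud x\sim m_j\mu_j^2 .
\end{equation}

\begin{lemma}\label{lem:weights}
We have $\sigma\sim\sigma_1$ for $r\geq\mu_1$, and
\begin{gather}
\omega^{p-2}w_jw_l\lesssim\sigma\qquad\text{for }j\neq l\text{ in }\{0\}\cup\cJ,\label{eq:w1}\\
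\Gamma\lesssim\eps^c\omega,\qquad\omega^{p-1}\Gamma\lesssim\sigma,\label{eq:w2}\\
w_l^{p-1}\Gamma_j\lesssim\eps^c\sigma,\qquad\int\sigma_lw_j\ud x\lesssim\eps^cm_j\mu_j^2\qquad\text{for }j\neq l\text{ in }\cJ.\label{eq:w3}
\end{gather}
\end{lemma}

\begin{proof}
If $N=6$, then $\sigma\sim mw_1$ and $w_0\leq2m$, so only the first bound in \eqref{eq:w2} needs a proof. For $r\leq\eps^{1/4}$ we have $\Gamma\lesssim m\eps^{1/2}w_1$. For $r\geq\eps^{1/4}$ we have $\Gamma\lesssim w_1\lesssim\eps W\lesssim\eps w_0$.

Let $N\geq7$. For $j\geq2$ we have $m\mu_j^2\sim\rho_j^D$, and hence
\begin{equation}\label{eq:sigmaj}
\sigma_j\sim\mu_{j-1}^{-D}w_j^{p-1}\la r/r_j\ra^{6-N}\sim\min\big(\mu_{j-1}^{-D}w_j^{p-1},\ \mu_{j-1}^{-2}w_j\big).
\end{equation}
Up to constants, the first entry of the minimum is the smaller one for $r\leq r_j$, and the second for $r\geq r_j$. It follows that for $K\geq1$,
\begin{equation}\label{eq:tail}
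\sigma_j\lesssim K^{N-2}m\rho_j^2w_{j-1}\lesssim K^{N-2}\rho_j\sigma_{j-1}\qquad\text{if }r\geq\mu_{j-1}/K .
\end{equation}
In particular $\sigma\sim\sigma_1$ for $r\geq1$. If $1\leq l<j$, then $\omega^{p-2}w_jw_l\leq\min(w_lw_j^{p-1},w_l^{p-1}w_j)$ and $w_l\leq\mu_{j-1}^{-D}$. So \eqref{eq:sigmaj} gives \eqref{eq:w1}.

Next, $\Gamma_1\lesssim\mu_2w_1$. For $j\geq2$ we have $\Gamma_j\lesssim\mu_{j-1}^{-D}\la r/\mu_j\ra^{-2}$. This is $\lesssim\rho_jw_j$ for $r\leq r_j$, and $\lesssim\rho_jw_{j-1}$ for $r_j\leq r\leq\mu_{j-1}$. For $r\geq\mu_{j-1}$, \eqref{eq:tail} gives $\Gamma_j\lesssim\rho_j^2w_{j-1}$. Thus $\Gamma\lesssim\eps^c\omega$.

For the first bound in \eqref{eq:w3}, let $K$ be a small positive power of $\eps^{-1}$. Suppose $l<j$. For $r\leq\mu_l/K$ we have $w_l^{p-1}\Gamma_j\lesssim(K^{-2}+\rho_j^2)\sigma_j$. For $r\geq\mu_l/K$ we use $w_l^{p-1}\Gamma_j\lesssim\sigma_j$ and \eqref{eq:tail}. Suppose $l>j$. Since $\Gamma_j\lesssim m\mu_{l-1}^{-D}$, we have $w_l^{p-1}\Gamma_j\lesssim mK^{N-6}\sigma_l$ for $r\leq Kr_l$. For $r\geq Kr_l$ we have $w_l^{p-1}\lesssim(K^{-4}+\rho_l^2)w_{l-1}^{p-1}$, and we conclude by induction on $l$, starting from \eqref{eq:w0}. The second bound in \eqref{eq:w2} follows as well.

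Finally, if $l<j$, then $w_j\lesssim\mu_j^Dr^{2-N}$ gives $\int\sigma_lw_j\lesssim m\mu_j^2(\mu_j/\mu_l)^{D-2}$. If $l>j$, then \eqref{eq:sigmaj} gives $\sigma_l\lesssim m\mu_l^2\mu_{l-1}^{D-2}r^{2-N}$, so $\int\sigma_lw_j\lesssim m\mu_l^2$. Both bounds are $\lesssim\eps^cm_j\mu_j^2$.
\end{proof}

\subsection{The modulation equations}
For $a\geq0$ define
\[
\cP^a:=\big\{\bq=(\bq_j(t))_{j\in\cJ}:\ \bq_j\in S(\eps^am_j/m)\big\},\qquad
\Phi^a:=\big\{\phi\in S(\eps^a\Gamma):\ \Delta\phi\in S(\eps^a\sigma)\big\}.
\]
An \emph{ansatz} is a function
\[
U=U[\bp,\phi]:=v+\sum_{j\in\cJ}Q_j+\phi,\qquad\text{with }\phi\in\Phi^0\text{ and }\bp-\bar\bp\in\cP^a\text{ for some }a>0 .
\]
For an ansatz, $\bp-\bar\bp\to0$ and $|\bp'|\lesssim m$. Since $|\Lambda^nW|\lesssim_nW$, we have $Q_j\in S(w_j)$ and $\pt Q_j\in S(m_jw_j)$ for $j\in\cJ$. For $j\in\{0\}\cup\cJ$ set
\[
\Omega_j:=\{w_j=\max_lw_l\},\qquad\beta_j:=\Gamma+\sum_{l\neq j}w_l,\qquad B_j:=U-Q_j,\qquad V_j:=f'(U)-f'(Q_j),
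\]
where $l$ ranges over $\{0\}\cup\cJ$. Then $B_j\in S(\beta_j)$, and Lemma~\ref{lem:weights} gives
\begin{equation}\label{eq:beta}
\beta_j\lesssim\omega,\qquad\omega^{p-2}\beta_jw_j\lesssim\sigma .
\end{equation}
With $I:=f(U)-f(v)-\sum_{j\in\cJ}f(Q_j)$, the error is
\begin{equation}\label{eq:error}
P(U)=\sum_{j\in\cJ}i\pt Q_j+i\pt\phi+\Delta\phi+I .
\end{equation}

\begin{lemma}\label{lem:nonvanish}
Every ansatz satisfies $|U|\sim\omega\gtrsim W$, $V_j\in S(\omega^{p-2}\beta_j)\subset S(\beta_j^{p-1})$ and $P(U)\in S(\sigma)$. Moreover, $I\in S(\sigma)$, and $I-f'(Q_j)B_j\in S(\beta_j^p)$ on $\Omega_j$.
\end{lemma}

\begin{proof}
We claim that
\begin{equation}\label{eq:segment}
|Q_j+sB_j|\sim\omega\qquad\text{on }\Omega_j,\text{ for }0\leq s\leq1 .
\end{equation}
It suffices to show that $\Re(\overline{Q_j}B_j)=o(w_j^2)$ on $\Omega_j$. By \eqref{eq:w2}, $\phi=o(\omega)$. Let $N\geq7$. On $\Omega_j$ we have $r\lesssim r_j$ if $j\geq2$, and $r\gtrsim r_{j+1}$ if $j<J$. Hence $w_l=o(w_j)$ for $|l-j|\geq2$. The phases of $Q_{j\pm1}$ differ from that of $Q_j$ by $\pm\frac\pi2+o(1)$, so the claim follows. Let $N=6$. For $r\leq\eps^{1/4}$, the phases of $v$ and $Q_1$ differ by $\frac\pi2+o(1)$, by \eqref{eq:ref} and \eqref{eq:vflat}. For $r\geq\eps^{1/4}$ we have $w_1=o(w_0)$. This proves \eqref{eq:segment}.

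On $\Omega_j$ we apply \eqref{eq:comp} in the formulas
\[
V_j=\int_0^1f''(Q_j+sB_j)B_j\ud s,\qquad
I-f'(Q_j)B_j=\int_0^1(1-s)f''(Q_j+sB_j)(B_j,B_j)\ud s-\sum_{l\neq j}f(Q_l).
\]
This gives the stated bounds for these two functions on $\Omega_j$. By \eqref{eq:beta} it also gives $I\in S(\sigma)$. Outside $\Omega_j$ we have $\beta_j\sim\omega$, and the two terms of $V_j$ are estimated separately. The bound on $P(U)$ follows from \eqref{eq:error} and \eqref{eq:w0}.
\end{proof}

When no derivative is taken, this proof does not lose the factor $\eps^{-\eta}$. Thus
\begin{equation}\label{eq:sharp}
|P(U[\bar\bp,0])|\lesssim\sigma,\qquad|V_j|\lesssim\omega^{p-2}\Big(|\phi|+\sum_{l\neq j}w_l\Big).
\end{equation}
For $j\in\cJ$, the projections of the error on $\ker L_{Q_j}$ are
\[
\Pi_j[\bp,\phi]:=\lambda_j^{-2}\|W\|_{L^2}^{-2}\big(\la P(U),\Lambda Q_j\ra,\ \la P(U),iQ_j\ra\big).
\]

\begin{lemma}\label{lem:mod}
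For every ansatz, $\cR_j:=\Pi_j[\bp,\phi]-\cO_j(\bp)\in S(\eps^cm_j)$. Let $a>0$, $\bq\in\cP^a$ and $\psi\in\Phi^a$. If $(\bp,\phi)$ is replaced by $(\bp+\bq,\phi+\psi)$, then $P(U)$ changes by an element of $S(\eps^a\sigma)$, and $\cR_j$ by an element of $S(\eps^{a+c}m_j)$.
\end{lemma}

\begin{proof}
Write $P(U)=i\pt Q_j+f'(Q_j)z_j-L_{Q_j}\phi+\cE_j$. By \eqref{eq:proj}, the first two terms contribute exactly $\cO_j(\bp)$ to $\Pi_j$. The third contributes nothing, since $\phi(t)\in H^2$. The rest is
\begin{equation}\label{eq:Ej}
\cE_j=\sum_{l\in\cJ\setminus\{j\}}i\pt Q_l+i\pt\phi+\big(I-f'(Q_j)B_j\big)+f'(Q_j)\Big(\sum_{l\neq j}Q_l-z_j\Big).
\end{equation}
Let $K$ be a small positive power of $\eps^{-1}$, and consider the annulus $\{\mu_j/K\leq r\leq K\mu_j\}$.

The last two terms of \eqref{eq:Ej} add up to $I-f'(Q_j)(z_j+\phi)$. Hence $\cE_j\in S(\sigma+|z_j|w_j^{p-1})$ everywhere. Both $\sigma_j$ and $|z_j|w_j^{p-1}$ are $\lesssim m_j\mu_j^{-D}\la r/\mu_j\ra^{-4}$. The integral of this weight against $w_j$ outside the annulus is $\lesssim K^{-2}m_j\mu_j^2$. The weights $\sigma_l$ with $l\neq j$ are covered by \eqref{eq:w3}.

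The annulus is contained in $\Omega_j$, and $\beta_j\lesssim\eps^cw_j$ on it. We check that there $\cE_j\in S(\eps^c\sigma_j+\sum_{l\neq j}\sigma_l)$.
\begin{itemize}
\item $\pt Q_l\in S(\sigma_l)$, and $\pt\phi\in S(m\Gamma)$ with $m\Gamma_j\lesssim K^2m\mu_j^2\sigma_j\lesssim\eps^c\sigma_j$.
\item The third term lies in $S(\beta_j^p)$, and $\beta_j^p\lesssim\eps^cw_j^{p-1}\beta_j\lesssim\eps^c\sigma$.
\item For $l>j$ we have $r\geq r_l$, so $w_j^{p-1}w_l\leq\mu_{l-1}^{-2}w_l\sim\sigma_l$.
\item $\sum_{0\leq l<j}Q_l-z_j\in S(\eps^c|z_j|)$. This follows from the smoothness of $W$ if $N\geq7$, and from \eqref{eq:vflat} if $N=6$. Moreover $|z_j|w_j^{p-1}\lesssim\sigma_j$ on the annulus.
\end{itemize}
Together with \eqref{eq:w0} and \eqref{eq:w3}, this proves $\cR_j\in S(\eps^cm_j)$.

For the last assertion, consider the family $(\bp+\tau\bq,\phi+\tau\psi)$, $0\leq\tau\leq1$. Replace $S(w)$ by the class of families $F$ with $F\in S(w)$ and $\partial_\tau F\in S(\eps^aw)$, uniformly in $\tau$. These classes obey the product rule and \eqref{eq:comp}. The functions $Q_j$, $\Lambda Q_j$, $\pt Q_j$, $\phi$, $\Delta\phi$ belong to them with the same weights as before. The weights and the regions do not depend on $\tau$. Hence the proofs above give $\partial_\tau P(U)\in S(\eps^a\sigma)$ and $\partial_\tau\cR_j\in S(\eps^{a+c}m_j)$, and we integrate in $\tau$.
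\end{proof}

\subsection{Improving the approximation}
We fix $\delta>0$ smaller than the finitely many exponents $c$ occurring in this section. These do not depend on the ansatz or on $a$. We alternately correct the parameters and the profile.

\begin{lemma}\label{lem:param}
Let $a\geq\delta$. Let $U=U[\bp,\phi]$ be an ansatz with $\bp-\bar\bp\in\cP^\delta$ and $P(U)\in S(\eps^a\sigma)$. There is $\bq\in\cP^a$ such that $P(U[\bp+\bq,\phi])\in S(\eps^a\sigma)$ and $\Pi_j[\bp+\bq,\phi]\in S(\eps^{a+\delta}m_j)$ for $j\in\cJ$.
\end{lemma}

\begin{proof}
By \eqref{eq:w0} and \eqref{eq:w3}, $\Pi_j[\bp,\phi]\in S(\eps^am_j)$. We solve $\cO'(\bar\bp)\bq=-\Pi[\bp,\phi]$, where $\cO'(\bar\bp)$ is the linearization of \eqref{eq:ode}. Write $\bq_j=(\vartheta_j,\xi_j)$.

If $N=6$, then $\cO_1'(\bar\bp)\bq=(\eps^{-2}(\eps^2\vartheta_1)',\ \xi_1'-\frac12\zeta_1'\vartheta_1)$, and we integrate from $-\infty$. If $N\geq7$, then $\cO_1'(\bar\bp)\bq=\bq_1'$, and for $j\geq2$
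\[
\cO_j'(\bar\bp)\bq=\Big(\vartheta_j'+\frac{D\gamma_j}{|t|}(\vartheta_j-\vartheta_{j-1}),\ \ \xi_j'-\frac{\gamma_j}{|t|}\big((D-2)\xi_j-D\xi_{j-1}\big)\Big).
\]
This is a triangular system of equations of the form $(|t|^\gamma y)'=|t|^\gamma F$, with $F\in S(|t|^{-1-b})$. We integrate from $-\infty$ if $\gamma<b$, and from a finite time otherwise. This gives $y\in S(|t|^{-b})$. In both cases we obtain $\bq\in\cP^a$.

The quantity $\lambda_j^{D-2}z_j\eee^{-i\theta_j}$ is an element of $S(m_j)$ times the exponential of a linear function of $\bp-\bar\bp$. Therefore $\cO_j(\bp+\bq)-\cO_j(\bp)-\cO_j'(\bar\bp)\bq\in S(\eps^{a+\delta}m_j)$. Lemma~\ref{lem:mod} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:profile}
Let $a\geq0$. Let $U$ be an ansatz with $P(U)\in S(\eps^a\sigma)$ and $\Pi_j\in S(\eps^{a+\delta}m_j)$ for $j\in\cJ$. There is $\psi\in\Phi^a$ such that $P(U+\psi)\in S(\eps^{a+\delta}\sigma)$. If $|P(U)|\lesssim\sigma$, then in addition $w_j^{p-1}|\psi|\lesssim\sigma$ for $j\in\cJ$.
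\end{lemma}

\begin{proof}
\textbf{Step 1: splitting the error.} Let $R:=|t|^{1/4}$ if $N\geq7$, and $R:=\eps^{1/3}$ if $N=6$. Then $mR^2+\mu_1/R\lesssim\eps^c$. Decompose $F:=-P(U)$ as
\[
F=F^\out+\sum_{j\in\cJ}F_j,\qquad F^\out:=(1-\chi(x/R))F,\qquad F_j:=\chi(x/R)\frac{\sigma_j}\sigma F .
\]
Let $\Xi\in\{\Lambda Q_j,iQ_j\}$. The assumption on $\Pi_j$, \eqref{eq:w3} and the bound $\int_{r\geq R}\sigma w_j\lesssim\eps^cm_j\mu_j^2$ give $\la F_j,\Xi\ra\in S(\eps^{a+\delta}m_j\mu_j^2)$. Subtracting from $F_j$ suitable multiples of the two functions $\chi(x/\lambda_j)\Xi$, we obtain $G_j\in S(\eps^a\sigma_j)$ supported in $\{r\leq2R\}$, with
\[
G_j\perp\ker L_{Q_j},\qquad F_j-G_j\in S(\eps^{a+\delta}\sigma_j).
\]

\textbf{Step 2: the inner corrections.} We solve $-L_{Q_j}\psi_j=G_j$. The real and imaginary parts of $\eee^{-i\theta_j}G_j$ give two scalar equations. They involve the rescaled operators $L^+$ and $L^-$, with kernel elements $\Xi=\Lambda W$ and $\Xi=W$ respectively. Let $\hat\Xi$ be a second radial solution, with $r^{N-1}(\Xi\hat\Xi'-\Xi'\hat\Xi)=1$. The potentials are smooth symbols of order $-4$, so $|(r\partial_r)^n\hat\Xi|\lesssim_n1+r^{2-N}$. For the scalar source $G$ we take the solution
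\[
\hat\Xi_{\lambda_j}(r)\int_0^r\Xi_{\lambda_j}G\,s^{N-1}\ud s-\Xi_{\lambda_j}(r)\int_0^r\hat\Xi_{\lambda_j}G\,s^{N-1}\ud s .
\]
For $r\leq\mu_j$ it lies in $S(\eps^ar^2\sigma_j)$. For $r\geq\mu_j$, orthogonality lets us replace $\int_0^r$ by $-\int_r^\infty$ in the first term. The solution is then a symbol with weight $\eps^a$ times
\[
\mathbf 1_{r\leq2R}\int_r^\infty\sigma_j(s)\,s\ud s+r^{2-N}\int_0^{\min(r,2R)}(s+\mu_j)^{N-2}\sigma_j(s)\,s\ud s .
\]
Up to constants, $(s+\mu_j)^4\sigma_j(s)$ is non-increasing and $(s+\mu_j)^{N-2}\sigma_j(s)$ is non-decreasing. Hence
\[
\psi_j\in S\big(\eps^a\min(r^2+\mu_j^2,R^2)\sigma_j\big),
\]
and $\psi_j\in\Phi^a$ by the equation. We have $\cL_U\psi_j-G_j=i\pt\psi_j+V_j\psi_j$. By Lemma~\ref{lem:nonvanish} and $w_0^{p-1}\lesssim m$, this is a symbol with weight $\eps^a$ times
\[
mR^2\sigma_j+\Gamma^{p-1}\Gamma_j+\sum_{l\in\cJ\setminus\{j\}}w_l^{p-1}\Gamma_j\lesssim\eps^c\sigma .
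\]

\textbf{Step 3: the outer correction.} We claim that $\cL_v\psi^\out=F^\out$ has a solution
\begin{equation}\label{eq:outer}
\psi^\out\in S(\eps^a\Gamma^\out),\qquad\Gamma^\out:=m_1\mu_1^D(r+R)^{2-N}\min\big((r+R)^2,m^{-1}\big)\lesssim\Gamma_1 .
\end{equation}
Continuity will follow from the bounds by elliptic regularity. We have $F^\out\in S(\eps^am_1\mu_1^D(r+R)^{2-N})$. For $b>1$ and $R\leq\ell$,
\begin{equation}\label{eq:conv}
\mathsf G_{b,\ell}*(r+R)^{2-N}\lesssim(r+R)^{2-N}\min(r+R,\ell)^2 .
\end{equation}
Indeed, for $|x|\leq\ell$ this is the usual bound for the Newtonian potential. For $|x|\geq\ell$, use $\|\mathsf G_{b,\ell}\|_{L^1}\lesssim\ell^2$ where $|y|\geq|x|/2$, and $\mathsf G_{b,\ell}(x-y)\lesssim\ell^2|x|^{-N}$ elsewhere.

If $N\geq7$, we take $\psi^\out:=\cG F^\out$. Since $m_1\sim|t|^{-1-\gamma_2}$ and $R(t-s)\geq R(t)$, Lemma~\ref{lem:free} applies to every $\pt^kF^\out$ with $\ell^2=|t|$ and $b=1+\gamma_2/2$. With \eqref{eq:conv}, it gives \eqref{eq:outer}.

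Let $N=6$. For $q\in\{2,4\}$ and small $\eta$, the weight $\eps^{2-\eta}(r+R)^{-q}=\eps^{2-\eta-q/3}(1+r/R)^{-q}$ gains a factor exponentially small in $s$ when $t$ is replaced by $t-s$. So Lemma~\ref{lem:free}, with $\ell=1$ and $b=2$, gives $\cG F^\out\in S(\eps^a\Gamma^\out)$. We set $\psi^\out:=\cG F^\out+h$, where $h$ must solve
\[
\cL_vh=G:=-f'(v)\cG F^\out\in S\big(\eps^{a+2}(r+R)^{-2}\la r\ra^{-6}\big).
\]
By \eqref{eq:fprime}, $|\la h,if'(v)h\ra|\leq\frac12\|v\|_{L^\infty}\|h\|_{L^2}^2$. Thus (A2) shows that solutions of this equation satisfy
\[
\ddt\|h\|_{L^2}\leq m\|h\|_{L^2}+\|G\|_{L^2}\leq\frac32\,\frac{\eps'}\eps\|h\|_{L^2}+\|G\|_{L^2}.
\]
Since $\|G\|_{L^2}\lesssim\eps^{a+2-\eta}$ and $a+2>\frac32$, the Duhamel integral from $-\infty$ converges. It defines the only solution that is $o(\eps^{3/2})$ in $L^2$, and $\|h\|_{L^2}\lesssim\eps^{a+2-\eta}$. The same estimate for backward difference quotients gives, by induction, $\|\pt^kh\|_{L^2}\lesssim\eps^{a+2-\eta}$ for all $k$. Now
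\[
h=\cG G-\cG(f'(v)h),
\]
and $\cG G\in S(\eps^{a+2}|\log R|\,W)=S(\eps^{a+2}W)$ by Lemma~\ref{lem:free}. Applying \eqref{eq:ladder} for $n=0,\dots,n_1-1$, we find $h\in S(\eps^{a+2}W)\subset S(\eps^a\Gamma^\out)$. This proves \eqref{eq:outer}.

In both cases the equation gives $\psi^\out\in\Phi^a$. We have $w_1^{p-1}\Gamma^\out\lesssim(\mu_1/R)^2\sigma_1$. Together with \eqref{eq:w3}, this yields
\begin{equation}\label{eq:outgain}
w_j^{p-1}\Gamma^\out\lesssim\eps^c\sigma\qquad\text{for all }j\in\cJ .
\end{equation}
Therefore $\cL_U\psi^\out-F^\out=V_0\psi^\out\in S(\eps^a\beta_0^{p-1}\Gamma^\out)\subset S(\eps^{a+c}\sigma)$.

\textbf{Step 4: conclusion.} The function $\psi:=\psi^\out+\sum_j\psi_j$ satisfies $P(U)+\cL_U\psi\in S(\eps^{a+\delta}\sigma)$. Each $U+s\psi$, $0\leq s\leq1$, is an ansatz. So Taylor's formula and \eqref{eq:w2} give
\[
f(U+\psi)-f(U)-f'(U)\psi\in S(\eps^{2a}\omega^{p-2}\Gamma^2)\subset S(\eps^{a+c}\sigma).
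\]
If $|P(U)|\lesssim\sigma$, then $|G_j|\lesssim\sigma_j$, and Step 2 gives $|\psi_j|\lesssim\Gamma_j$. The last assertion then follows from \eqref{eq:w2} and \eqref{eq:outgain}.
\end{proof}

\begin{proposition}\label{prop:approx}
There is an ansatz $U=U[\bp,\phi]$ such that $w_j^{p-1}|\phi|\lesssim\sigma$ for $j\in\cJ$, and
\[
U,\nabla U\in S(\eps^{-C}W)\ \text{ for some }C,\qquad P(U),\nabla P(U)\in S(\eps^MW)\ \text{ for every }M .
\]
\end{proposition}

\begin{proof}
Since $\cO(\bar\bp)=0$, Lemmas~\ref{lem:nonvanish} and~\ref{lem:mod} allow us to apply Lemma~\ref{lem:profile} to $U[\bar\bp,0]$ with $a=0$. By \eqref{eq:sharp}, the resulting correction satisfies $w_j^{p-1}|\psi^{(0)}|\lesssim\sigma$. We then apply Lemmas~\ref{lem:param} and~\ref{lem:profile} with $a=n\delta$, for $n=1,2,\dots$ This gives corrections $\bq^{(n)}\in\cP^{n\delta}$ and $\psi^{(n)}\in\Phi^{n\delta}$, after which the error lies in $S(\eps^{(n+1)\delta}\sigma)$.

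We sum the corrections as in Borel's lemma:
\[
(\bp,\phi):=(\bar\bp,\psi^{(0)})+\sum_{n\geq1}\big(1-\chi(t/T_n)\big)(\bq^{(n)},\psi^{(n)}).
\]
The cut-offs are bounded in $S(1)$, because $m\gtrsim1/|t|$. Choose $T_n\to-\infty$ so fast that the first $n$ seminorms of the $n$-th term in $\cP^{(n-1)\delta}\times\Phi^{(n-1)\delta}$ are at most $2^{-n}$. Then $(\bp,\phi)$ differs from the $n$-th iterate by an element of $\cP^{n\delta}\times\Phi^{n\delta}$. By Lemma~\ref{lem:mod}, the error lies in $S(\eps^M\sigma)$ for every $M$. Since $\phi-\psi^{(0)}\in\Phi^\delta$, \eqref{eq:w2} gives $w_j^{p-1}|\phi|\lesssim\sigma$.

The weights $\omega$, $\sigma$ and $\Gamma$ lie between $\eps^CW$ and $\eps^{-C}W$. So \eqref{eq:interior} gives $U,\nabla U\in S(\eps^{-C}W)$ for every ansatz. To control the gradient of the error, we make one more correction, $\psi:=-\cG P(U)$. By \eqref{eq:ladder}, the equation and \eqref{eq:interior}, the functions $\psi$, $\Delta\psi$ and $\nabla\psi$ lie in $S(\eps^MW)$ for every $M$. Since $P(U+\psi)=f(U+\psi)-f(U)$, the ansatz $U+\psi$ has all the required properties.
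\end{proof}

\section{Energy Estimates}\label{sec:energy}

From now on, $U$ is given by Proposition~\ref{prop:approx}. Then $f'(U)$ and $\nabla f'(U)$ belong to $S(\eps^{-C}W^{p-1})$, so the equation $\cL_Ug=F$ is well posed in $H^1$. The identities below are computed for $H^2$ solutions and extend by density. We write $a_j^\pm:=\la\alpha_{Q_j}^\pm,g\ra$ and $a^\pm:=(a_j^\pm)_{j\in\cJ}$.

\begin{proposition}\label{prop:energy}
There are time-dependent norms $\cN$ and quadratic forms $\cH$ on $H^1$ such that
\begin{gather}
\eps\|g\|_{H^1}\lesssim\cN(g)\lesssim\eps^{-1}\|g\|_{H^1},\qquad\cN(\eee^{i\theta_j}h_{\lambda_j})\lesssim_h1\quad\text{for }h\in C_c^\infty,\label{eq:N}\\
|\cH(g)|+|a^+|^2+|a^-|^2\lesssim\cN(g)^2\lesssim\cH(g)+C(|a^+|^2+|a^-|^2).\label{eq:Hcoer}
\end{gather}
Moreover, every solution of $\cL_Ug=0$ satisfies
\begin{equation}\label{eq:Hder}
\Big|\ddt\cH(g)\Big|\lesssim m\,\cN(g)^2,\qquad\Big|\ddt a_j^\pm\mp\frac\nu{\lambda_j^2}a_j^\pm\Big|\leq\frac{o(1)}{\lambda_j^2}\,\cN(g).
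\end{equation}
\end{proposition}

The proof occupies the next two subsections. Since $\pt g=-iL_Ug$, \eqref{eq:eigen} gives in both cases
\begin{equation}\label{eq:ader}
\ddt a_j^\pm\mp\frac\nu{\lambda_j^2}a_j^\pm=\la\alpha_{Q_j}^\pm,iV_jg\ra+O(m\|g\|_{\dot H^1}).
\end{equation}

\subsection{Coercivity near a tower for $N\geq7$}
We take $\cN(g)^2:=\|g\|_{\dot H^1}^2+m\|g\|_{L^2}^2$, so that \eqref{eq:N} is clear. Let $V:=f'(U)$. Then $|V|\lesssim\omega^{p-1}$. Since $|\pt U|\lesssim m\omega$, we also have $|\pt V|\lesssim m\omega^{p-1}$. Lemma~\ref{lem:nonvanish} and the separation of scales give
\begin{equation}\label{eq:decouple}
\Big\|V-\sum_jf'(Q_j)\Big\|_{L^{N/2}}\to0 .
\end{equation}
Consequently $\|V_jw_j\|_{L^{2N/(N+2)}}\to0$, and \eqref{eq:ader} implies the second bound in \eqref{eq:Hder}. By \eqref{eq:sharp}, \eqref{eq:w1} and Proposition~\ref{prop:approx}, we have $|V_j|w_j\lesssim\sigma$. Hence
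\begin{equation}\label{eq:Vint}
\int|V_j|w_j^2\ud x\lesssim m\mu_j^2 .
\end{equation}

\begin{lemma}\label{lem:kernel}
For each $j$ and each $\Xi\in\{\Lambda Q_j,iQ_j\}$ there is a function $\tilde\Xi$ such that
\[
|\tilde\Xi|\lesssim w_j,\qquad|\pt\tilde\Xi|\lesssim mw_j,\qquad\|L_U\tilde\Xi\|_{\dot H^{-1}}\lesssim m\mu_j^2,\qquad\|\tilde\Xi-\Xi\|_{L^{2N/(N+2)}}=o(\mu_j^2).
\]
\end{lemma}

\begin{proof}
On radial functions, $\cK:=(-\Delta)^{-1}$ has the kernel $\frac1{N-2}\max(r,s)^{2-N}$ with respect to $s^{N-1}\mathrm ds$. The inequality $\max(r,s)\max(s,s')\geq s\max(r,s')$ gives
\begin{equation}\label{eq:3G}
\cK\big(|h|\,\cK|F|\big)\leq[h]\,\cK|F|,\qquad[h]:=\int_0^\infty|h(s)|\,s\ud s .
\end{equation}
Let $\chi_l:=\chi(x/(K\mu_l))-\chi(Kx/\mu_l)$ and $V^\flat:=(1-\sum_l\chi_l)V$. We fix the constant $K$ so large that $[V^\flat]\leq\frac12$. By \eqref{eq:3G}, the series $\cK^\flat:=\sum_{n\geq0}(\cK V^\flat)^n\cK$ inverts $-\Delta-V^\flat$ and satisfies $|\cK^\flat F|\leq2\cK|F|$. Set
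\[
\tilde\Xi:=\cK^\flat\big(\chi_jf'(Q_j)\Xi\big).
\]
The first two bounds follow from $\cK(w_j^p)=w_j$, $\pt\cK^\flat=\cK^\flat(\pt V^\flat)\cK^\flat$ and $[\pt V^\flat]\lesssim m$.

Since $L_{Q_j}\Xi=0$, we have $\tilde\Xi-\Xi=\cK^\flat(\Theta\Xi)$ with $\Theta:=(1-\chi_j)V_j-\sum_{l\neq j}\chi_lV$. For $l\neq j$, on the support of $\chi_l$,
\begin{equation}\label{eq:cross}
|V|\lesssim\mu_l^{-2},\qquad\mu_l^Dw_j\lesssim\min(\mu_l/\mu_j,\mu_j/\mu_l)^D\lesssim m\mu_j^2 .
\end{equation}
With \eqref{eq:Vint}, this gives $\int|\Theta|w_j^2\lesssim m\mu_j^2$. If $r/\mu_j$ lies in a compact subset of $(0,\infty)$, then $\max(r,s)^{2-N}\lesssim\mu_j^{-D}w_j(s)$, and so
\begin{equation}\label{eq:core}
|\tilde\Xi-\Xi|(r)\lesssim m\mu_j^{2-D}.
\end{equation}
Since $W\in L^{2N/(N+2)}$ for $N\geq7$, the last bound of the lemma follows by rescaling and dominated convergence. Finally,
\[
L_U\tilde\Xi=-\chi_jf'(Q_j)(\tilde\Xi-\Xi)-\chi_jV_j\tilde\Xi-\sum_{l\neq j}\chi_lV\tilde\Xi .
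\]
We test this against a radial $g$ and use $|g|\lesssim r^{-D}\|g\|_{\dot H^1}$. The three terms are $O(m\mu_j^2\|g\|_{\dot H^1})$, by \eqref{eq:core}, \eqref{eq:Vint} and \eqref{eq:cross} respectively.
\end{proof}

Let $b(g)\in\bR^{2J}$ be the vector of the numbers $\lambda_j^{-2}\la i\tilde\Xi,g\ra$. We have $\|w_j\|_{L^{2N/(N+2)}}\sim\mu_j^2$. So Lemma~\ref{lem:kernel} gives $|b|\lesssim\|g\|_{\dot H^1}$ and, along the flow, $|b'|\lesssim m\|g\|_{\dot H^1}$. For a large constant $C_1$, set
\[
\cH(g):=\la L_Ug,g\ra+m\|g\|_{L^2}^2+C_1|b|^2 .
\]
We have $\ddt\la L_Ug,g\ra=-\la(\pt V)g,g\ra$ and $\ddt\|g\|_{L^2}^2=2\la iVg,g\ra$. Since $\|\omega^{p-1}\|_{L^{N/2}}\lesssim1$, the first bound in \eqref{eq:Hder} follows.

The left inequality in \eqref{eq:Hcoer} is clear. Suppose that the right one fails for all choices of the constants. Then there are $t_n\to-\infty$ and $g_n$ with $\|g_n\|_{\dot H^1}=1$, $a^\pm(g_n)\to0$, $b(g_n)\to0$ and $\limsup\la L_Ug_n,g_n\ra\leq0$. After extraction, $\eee^{-i\theta_j}(g_n)_{1/\lambda_j}\rightharpoonup h_j$ in $\dot H^1$ for each $j$. Since the scales separate, $\sum_j\|h_j\|_{\dot H^1}^2\leq1$. By Lemma~\ref{lem:kernel}, each $h_j$ is orthogonal to $\alpha_W^\pm$, $W$ and $i\Lambda W$. These functions belong to $\dot H^{-1}$, so Lemma~\ref{lem:coer} and \eqref{eq:nondeg} give $\la L_Wh_j,h_j\ra\gtrsim\|h_j\|_{\dot H^1}^2$. By \eqref{eq:decouple},
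\[
\lim_n\la L_Ug_n,g_n\ra=1-\sum_j\|h_j\|_{\dot H^1}^2+\sum_j\la L_Wh_j,h_j\ra>0,
\]
which is a contradiction. This proves Proposition~\ref{prop:energy} for $N\geq7$.

\subsection{A virial-type correction for $N=6$}
We drop the index $1$ from $Q$, $\lambda$ and $\theta$. By \eqref{eq:sharp}, (A2) and Proposition~\ref{prop:approx}, we have $|V_1|\lesssim|v|+|\phi|\lesssim m$. Lemma~\ref{lem:nonvanish} gives
\[
V_1-f'(v)=V_0-f'(Q)\in S(\min(w_0,w_1)+\Gamma),
\]
and this weight is $O(\lambda^{1-\eta})$ in $L^3$. Using (A2) again, we obtain
\begin{equation}\label{eq:V6}
\|V_1\|_{L^\infty}+\|\pt V_1\|_{L^3}\lesssim m,\qquad\|\pt V_1\|_{L^\infty}\lesssim\lambda^{-\eta}.
\end{equation}

Write $g=g^\perp+\Xi$, where $\Xi$ is the $\dot H^1$-orthogonal projection of $g$ on $\ker L_Q$. Define
\[
b(g):=\lambda^{-2}\big(\la Q,g\ra,\la i\Lambda Q,g\ra\big),\qquad
\cN(g)^2:=\|g^\perp\|_{\dot H^1}^2+m\|g\|_{L^2}^2+\lambda^{1/2}|b|^2 .
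\]
The small weight in front of $b$ absorbs the logarithm in the bound
\[
\lambda^{-2}\int W_\lambda|h|\ud x\lesssim|\log\lambda|\,\|h\|_{H^1},
\]
which follows from H\"older's inequality on $\{r\leq1\}$ and $\{r\geq1\}$. By this bound and \eqref{eq:nondeg}, we have $\|\Xi\|_{\dot H^1}\lesssim|b|+|\log\lambda|\|g^\perp\|_{H^1}$. Moreover, $\|\Xi\|_{L^2}\lesssim\lambda\|\Xi\|_{\dot H^1}$ and $|\Xi|+r|\nabla\Xi|\lesssim W_\lambda\|\Xi\|_{\dot H^1}$. With Hardy's inequality, we deduce
\begin{gather}
\|g\|_{\dot H^1}+\lambda^{-2}\int W_\lambda|g|\ud x\lesssim\lambda^{-1/4}\cN,\qquad\|\Xi\|_{L^2}\lesssim\lambda^{3/4}\cN,\label{eq:g6}\\
\int_{r\geq\sqrt\lambda}\big(|\nabla g|^2+r^{-2}|g|^2\big)\ud x\lesssim\|g^\perp\|_{\dot H^1}^2+\lambda^2\|\Xi\|_{\dot H^1}^2\lesssim\cN^2 .\label{eq:ext6}
\end{gather}
Now \eqref{eq:N} follows. The right side of \eqref{eq:ader} is $O(m\lambda^{-1/4}\cN)$, which gives the second bound in \eqref{eq:Hder}.

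Let $\tilde\chi:=\chi(x/\sqrt\lambda)$. We introduce the skew-symmetric operator
\[
A:=\frac{\lambda'}\lambda\Big(\tilde\chi\,x\cdot\nabla+\frac12\operatorname{div}(\tilde\chi x)\Big)-i\theta'\tilde\chi
\]
and, for a large constant $C_1$, the form
\[
\cH(g):=\la(L_U+iA)g,g\ra+C_1m\int(1-\tilde\chi)|g|^2\ud x+\lambda^{1/2}|b|^2 .
\]
H\"older's inequality on $\{r\leq2\sqrt\lambda\}$ gives
\[
\|Ag\|_{L^{3/2}}+\|(\pt A)g\|_{L^{3/2}}+\|\tilde\chi g\|_{L^{3/2}}\lesssim\lambda^{1-\eta}\|g\|_{\dot H^1}.
\]
By \eqref{eq:V6} and \eqref{eq:g6}, it follows that
\begin{equation}\label{eq:Asmall}
|\la iAg,g\ra|+|\la i(\pt A)g,g\ra|+|\la Ag,V_1g\ra|+m\int\tilde\chi|g|^2\ud x\lesssim\lambda^{1/2-\eta}\cN^2 .
\end{equation}
Also $\la L_Ug,g\ra=\la L_Qg^\perp,g^\perp\ra+O(m\|g\|_{L^2}^2)$ and $a^\pm(g)=a^\pm(g^\perp)$. So Lemma~\ref{lem:coer} gives \eqref{eq:Hcoer}.

It remains to differentiate $\cH$. Since $L_U=L_Q-V_1$,
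\begin{align*}
\ddt\la(L_U+iA)g,g\ra={}&-\la(\pt f'(Q))g,g\ra-2\la Ag,L_Qg\ra\\
&-\la(\pt V_1)g,g\ra+2\la Ag,V_1g\ra+\la i(\pt A)g,g\ra .
\end{align*}
The second line is $O(m\cN^2)$. This follows from \eqref{eq:Asmall}, \eqref{eq:V6}, \eqref{eq:g6} and
\[
|\la(\pt V_1)g,g\ra|\lesssim\|\pt V_1\|_{L^3}\|g^\perp\|_{L^3}^2+\|\pt V_1\|_{L^\infty}\|\Xi\|_{L^2}^2 .
\]
For the first line, the scaling and phase covariance of $f'$ give
\[
-\la(\pt f'(Q))g,g\ra=\frac{\lambda'}\lambda\big\la\big(2f'(Q)+x\cdot\nabla f'(Q)\big)g,g\big\ra+2\theta'\la ig,f'(Q)g\ra .
\]
Next we integrate by parts. We have $|f'(Q)|+|x\cdot\nabla f'(Q)|\lesssim r^{-2}$. So all terms containing $1-\tilde\chi$ or a derivative of $\tilde\chi$ are controlled by \eqref{eq:ext6}, and
\[
-2\la Ag,L_Qg\ra=-\frac{\lambda'}\lambda\Big(2\|\nabla g\|_{L^2}^2+\big\la(x\cdot\nabla f'(Q))g,g\big\ra\Big)-2\theta'\la ig,f'(Q)g\ra+O(m\cN^2).
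\]
Thus the first line equals
\[
-2\frac{\lambda'}\lambda\la L_Qg,g\ra+O(m\cN^2)=-2\frac{\lambda'}\lambda\la L_Qg^\perp,g^\perp\ra+O(m\cN^2)=O(m\cN^2).
\]
The kernel component has disappeared, which is the purpose of $A$.

Since $|f'(U)|\lesssim m+r^{-2}$, \eqref{eq:ext6} also gives $|\ddt\int(1-\tilde\chi)|g|^2|\lesssim\cN^2$. Moreover $|m'|\lesssim m^2$. Finally, $L_Q(iQ)=L_Q\Lambda Q=0$ and $|V_1|\lesssim m$ imply
\[
|b'|\lesssim m\lambda^{-2}\int W_\lambda|g|\ud x\lesssim m\lambda^{-1/4}\cN,
\]
so that $|\ddt(\lambda^{1/2}|b|^2)|\lesssim m\cN^2$. The proof of Proposition~\ref{prop:energy} is complete.

\subsection{Control of the stable and unstable components}
For functions on $(-\infty,T]$, let $|g|_M:=\sup_{t\leq T}\eps(t)^{-M}\|g(t)\|_{H^1}$.

\begin{lemma}\label{lem:linear}
Let $M$ be large, and let $T$ be sufficiently negative depending on $M$. For $|F|_{M+3}<\infty$ and $\ba\in\bR^\cJ$, there is a unique solution of $\cL_Ug=F$ with $|g|_M<\infty$ and $a^+(g(T))=\ba$. Moreover, for each $k\geq0$ there is $C_k$, independent of $M$, such that for $T$ sufficiently negative
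\begin{equation}\label{eq:linear}
\sum_{l\leq k}|\pt^lg|_M\lesssim\sum_{l\leq k}|\pt^lF|_{M+C_k}+\eps(T)^{-M-C_k}|\ba| .
\end{equation}
One can take $C_0=3$, and the implicit constant does not depend on $T$.
\end{lemma}

\begin{proof}
Consider a solution on $[T',T]$ and a large exponent $q$. Put
\[
\Sigma:=\sup_{[T',T]}\eps^{-q}\cN(g),\qquad\cF:=\eps(T)^{-q}|a^+(T)|+\sup_{[T',T]}\eps^{-q}m^{-1}\cN(iF).
\]
By \eqref{eq:Hcoer}, the source adds $O(\cN(g)\cN(iF))$ and $O(\cN(iF))$ to the two right sides in \eqref{eq:Hder}. Since $\int_{-\infty}^tm\eps^{2q}\lesssim q^{-1}\eps(t)^{2q}$, we get
\[
\eps^{-2q}|\cH|\lesssim\eps(T')^{-2q}\cN(g(T'))^2+q^{-1}(\Sigma^2+\Sigma\cF).
\]
As $m\lambda_j^2\to0$, we may assume that $q\eps'/\eps\leq\frac12\nu\lambda_j^{-2}$. We integrate the equation for $\eps^{-q}a_j^-$ forward from $T'$, and the equation for $\eps^{-q}a_j^+$ backward from $T$:
\begin{equation}\label{eq:aplus}
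\eps^{-q}|a^-|\lesssim\eps(T')^{-q}\cN(g(T'))+o(1)\Sigma+\cF,\qquad\eps^{-q}|a^+|\lesssim o(1)\Sigma+\cF .
\end{equation}
Here $o(1)\to0$ as $T\to-\infty$. For $q$ large, \eqref{eq:Hcoer} now gives
\begin{equation}\label{eq:apriori}
\Sigma\lesssim\eps(T')^{-q}\cN(g(T'))+\cF .
\end{equation}
Taking $q=M-2$ and $T'\to-\infty$ proves uniqueness.

For existence, take $q=M+1$. Fix $h\in C_c^\infty$ with $\la\alpha_W^+,h\ra=1$, and let $X$ be the span of the functions $\eee^{i\theta_j}h_{\lambda_j}$, $j\in\cJ$, at time $T'$. We have $a_l^+(\eee^{i\theta_j}h_{\lambda_j})=\delta_{jl}+o(1)$, so $\cN\lesssim|a^+|$ on $X$ by \eqref{eq:N}. If $g(T')\in X$, then \eqref{eq:aplus} and \eqref{eq:apriori} give $\Sigma\lesssim\cF$. For $F=0$, this shows that the linear map $X\ni g(T')\mapsto a^+(T)\in\bR^\cJ$ is injective, hence bijective. So for any $F$ we can choose $g(T')\in X$ with $a^+(T)=\ba$. A weak limit as $T'\to-\infty$ is the required solution. By \eqref{eq:N} and $m^{-1}\lesssim\eps^{-1}$, it satisfies \eqref{eq:linear} with $k=0$.

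For $k=1$, let $\mathrm d_\tau g(t):=\tau^{-1}(g(t)-g(t-\tau))$, $\tau>0$. Then $|\mathrm d_\tau g|_M<\infty$ and
\[
\cL_U\mathrm d_\tau g=\mathrm d_\tau F-(\mathrm d_\tau f'(U))\,g(\cdot-\tau).
\]
As $\tau\to0$, $a^+(\mathrm d_\tau g(T))$ tends to $a^+(\pt g(T))$. By the equation, this limit is at most $\eps(T)^{-C}(\|g(T)\|_{H^1}+\|F(T)\|_{H^1})$ in size. We apply the case $k=0$ to $\mathrm d_\tau g$, and to $g$ with a larger exponent, and let $\tau\to0$. Higher derivatives follow by induction.
\end{proof}

\section{Fixed Point Argument}\label{sec:fixed}

\subsection{The exact solution}

\begin{proposition}\label{prop:exact}
There is a smooth solution $u=U+g$ of \eqref{eq:nls} on some interval $(-\infty,T]$ such that $g,\nabla g\in S(\eps^MW)$ for every $M$.
\end{proposition}

\begin{proof}
We must solve
\[
\cL_Ug=-P(U)-\NL(g),\qquad\NL(g):=\int_0^1(1-s)f''(U+sg)(g,g)\ud s .
\]

\textbf{Step 1: the spaces.} Let $n_2:=n_0n_1+1$ and $k\geq2n_2$. Set $\|h\|_Y:=\|(|h|+|\nabla h|)/W\|_{L^\infty}$ and
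\[
\|g\|_{k,M}:=\sup_{t\leq T}\eps^{-M}\Big(\sum_{l\leq k}\|\pt^lg\|_{H^1}+\sum_{n\leq n_1}\ \sum_{l\leq k-nn_0}\|\pt^lg\|_{Z_n}+\sum_{l\leq k-n_2}\|\pt^lg\|_Y\Big).
\]
Define $\|F\|_{k,M}'$ in the same way, with $Z_n'$ instead of $Z_n$ and without the last sum. Let $g=\cT F$ be the solution from Lemma~\ref{lem:linear} with $\ba=0$. After increasing $C_k$, we have
\begin{equation}\label{eq:T}
\|\cT F\|_{k,M}\lesssim\|F\|_{k,M+C_k}' .
\end{equation}
Indeed, the $H^1$ norms are bounded by \eqref{eq:linear}. The $Z_n$ norms are bounded by induction on $n$, using \eqref{eq:ladder} and $g=\cG(F-f'(U)g)$. The $Y$ norms are bounded by \eqref{eq:interior} and $\Delta g=F-f'(U)g-i\pt g$.

\textbf{Step 2: contraction.} Let $M$ be large and $\|g\|_{k,M}\leq1$. Then $|U+sg|\gtrsim W$, so $|f^{(j)}(U+sg)|\lesssim W^{p-j}$ for $j\geq2$. For $l\leq k$, $\pt^l\NL(g)$ is a sum of integrals of terms $f^{(j)}(U+sg)(h_1,\dots,h_j)$. Each factor is a time derivative of $U$ or of $g$, and at least two factors come from $g$. Since $k\geq2n_2$, at most one factor is a derivative of $g$ of order greater than $k-n_2$. We estimate all factors in $Y$, except the highest derivative of $g$. This gives
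\[
|\pt^l\NL(g)|\lesssim\eps^{M-C_k}W^{p-1}\sum_{l'\leq l}|\pt^{l'}g|,\qquad
|\nabla\pt^l\NL(g)|\lesssim\eps^{M-C_k}\sum_{l'\leq l}\big(|\pt^{l'}g|+|\nabla\pt^{l'}g|\big).
\]
The same argument applies to the differential $\NL'(g)h=\int_0^1f''(U+sg)(g,h)\ud s$. Hence, on the unit ball,
\[
\|\NL(g)-\NL(\tilde g)\|_{k,2M-C_k}'\lesssim\|g-\tilde g\|_{k,M}.
\]
Fix $k=2n_2$ and a large $M>2C_k$. The constants do not depend on $T$. By \eqref{eq:T} and Proposition~\ref{prop:approx}, for $T$ sufficiently negative the map $g\mapsto-\cT(P(U)+\NL(g))$ is a contraction of the unit ball. Let $g$ be its fixed point.

\textbf{Step 3: decay.} The source $-P(U)-\NL(g)$ has finite norm $\|\cdot\|'_{k,2M-C_k}$. Apply Lemma~\ref{lem:linear} with the improved exponent on a smaller half-line $(-\infty,T']$, with $\ba=a^+(g(T'))$. By uniqueness, the resulting solution is $g$. As in Step 1, we obtain $\|g\|_{k,2M-2C_k}<\infty$. By iteration, $\|g\|_{k,M}<\infty$ for every $M$.

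\textbf{Step 4: regularity.} Suppose that $k\geq2n_2$ and that $\|g\|_{k,M}<\infty$ for every $M$. The function $h:=\pt^kg$ solves
\[
\cL_Uh=-\big(f'(U+g)-f'(U)\big)h+G,
\]
where $G$ involves only the derivatives $\pt^lg$ with $l<k$. Terms of total order $k+1$ still contain at most one derivative of $g$ of order greater than $k-n_2$. Thus $|G|_M+|\pt G|_M<\infty$ for every $M$. The coefficient $f'(U+g)-f'(U)$ and its time derivative are $O(\eps^M)$ in $W^{1,\infty}$ for every $M$.

We apply \eqref{eq:linear}, without derivatives, to $\mathrm d_\tau h$ on $(-\infty,T']$. For $T'$ sufficiently negative, the term containing $\mathrm d_\tau h$ on the right is absorbed by the left side. On $[T',T]$ we use Gronwall's inequality. Letting $\tau\to0$ gives $|\pt^{k+1}g|_M<\infty$ for every $M$. The argument of Step 1, with the pointwise bound on $\NL(g)$ from Step 2, then gives $\|g\|_{k+1,M}<\infty$. By induction, $g,\nabla g\in S(\eps^MW)$ for every $M$. Since $u$ has no zeros, it is smooth by elliptic regularity.
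\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We use the bound $\|\nabla\phi\|_{L^2}^2\leq\int|\phi||\Delta\phi|$.

\textbf{The case $N\geq7$.} By Lemma~\ref{lem:weights} and \eqref{eq:w0}, we have $\|\phi\|_{L^2}\to0$ and $\|\nabla\phi\|_{L^2}^2\lesssim\int\omega\sigma\lesssim m$. Since $\bp-\bar\bp\to0$, the solution from Proposition~\ref{prop:exact} satisfies \eqref{eq:main} with $\lambda_j^*=\mu_j$.

\textbf{The case $N=6$.} Let $v$ be admissible, and let $u=v+Q_1+\phi+g$ be given by Proposition~\ref{prop:exact}. Since $\Gamma\lesssim m\eps^2(r+\eps)^{-2}\la r\ra^{-2}$, we have
\begin{equation}\label{eq:step}
\|u-v-Q_1\|_{H^1}\lesssim\eps^{2-\eta}.
\end{equation}
We check that $u$ is admissible. Since $\|u-Q_1\|_{L^\infty}\lesssim m=o(\eps^{-2})$,
\begin{equation}\label{eq:origin}
u(t,0)=(1+o(1))\,\eee^{i\zeta_1}\mu_1^{-2},\qquad\|u(t)\|_{L^\infty}=(1+o(1))\,\mu_1^{-2}.
\end{equation}
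Thus $\tilde m:=|u(t,0)|\sim\eps^{-2}$. We have $|u|\gtrsim W$, $u\in S(\omega)$ and $\omega\lesssim\eps^{-2}W$. Hence $|\pt^ku|\lesssim_k\eps^{-3}W=o(\tilde m^2)W$. Finally, $\|\pt u\|_{L^3}\lesssim m\leq\tilde m$. This proves (A1)--(A3).

The stationary solution $u_1:=W$ is admissible. We can therefore define $u_2,\dots,u_J$ successively, applying the construction to $v=u_{j-1}$. Denote the reference parameters at that step by $\zeta_j^*$ and $\lambda_j^*$, and put $\zeta_1^*=0$, $\lambda_1^*=1$. By \eqref{eq:ref} and \eqref{eq:origin},
\[
\eee^{i(\zeta_j^*-\zeta_{j-1}^*)}\to i,\qquad(\log\lambda_j^*)'=(1+o(1))(\lambda_{j-1}^*)^{-2},
\]
and $\lambda_j^*/\lambda_{j-1}^*\to0$ by \eqref{eq:msmall}. For $v=W$ we take $\zeta_2^*=\frac\pi2$ and $\lambda_2^*=\eee^t$. Summing \eqref{eq:step} over the steps gives \eqref{eq:main} for $u=u_J$. For $j\geq3$,
\[
\ddt\Big(\frac{\lambda_{j-2}^*}{\lambda_{j-1}^*}\Big)^2=-(2+o(1))(\lambda_{j-1}^*)^{-2}=-(2+o(1))(\log\lambda_j^*)',
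\]
and integration gives \eqref{eq:rates6}.

It remains to prove the rate of convergence for $J=2$. Here $v=W$, $m=1$ and $\eps=\eee^t$. On $\Omega_1$ we have $r\lesssim\sqrt\eps$ and $\beta_1\lesssim1$, so \eqref{eq:Ej} gives $\cE_1\in S(1+rw_1)$. On $\Omega_0$ we have $r\gtrsim\sqrt\eps$ and $\cE_1\in S(w_1)$. Hence $\int|\cE_1|w_1\lesssim\eps^{3-\eta}$, that is, $\cR_1=O(\eps^{1-\eta})$. Since $\Pi_1=O(\eps^M)$, the functions $\vartheta:=\theta_1-\frac\pi2$ and $\xi:=\log\lambda_1-t$ satisfy
\[
\vartheta'+2\sin\vartheta=O(\eee^{(1-\eta)t}),\qquad\xi'=\cos\vartheta-1+O(\eee^{(1-\eta)t}).
\]
Both tend to $0$ as $t\to-\infty$, so both are $O(\eee^{(1-\eta)t})$. Together with \eqref{eq:step}, this finishes the proof. \qed

\appendix
\section{Computation of the concentration rates}\label{app}

Near the bubble $Q=Q_j$, the larger bubbles look like the constant $z=z_j$. The main part of the error there is $\Psi:=i\pt Q+f'(Q)z$. We have
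\[
i\pt Q=-\theta'Q-i\frac{\lambda'}\lambda\Lambda Q,\qquad\la W,\Lambda W\ra=-\|W\|_{L^2}^2,\qquad\int pW^{p-1}\Lambda W=-D\int W^p .
\]
Using the symmetry of $f'(Q)$, we obtain the exact identities
\begin{equation}\label{eq:proj}
\begin{aligned}
\la\Psi,\Lambda Q\ra&=\lambda^2\|W\|_{L^2}^2\big(\theta'-D\kappa\lambda^{D-2}\Re(z\eee^{-i\theta})\big),\\
\la\Psi,iQ\ra&=\lambda^2\|W\|_{L^2}^2\big(\lambda'/\lambda+\kappa\lambda^{D-2}\Im(z\eee^{-i\theta})\big),
\end{aligned}
\end{equation}
which lead to \eqref{eq:ode}.

\begin{lemma}\label{lem:ref}
The system $\cO(\bar\bp)=0$ has a solution satisfying \eqref{eq:ref}.
\end{lemma}

\begin{proof}
Let $N\geq7$ and $\zeta_j=(j-1)\frac\pi2$. The system becomes $\mu_1'=0$ and $\mu_j'/\mu_j=\kappa\mu_j^{D-2}\mu_{j-1}^{-D}$ for $j\geq2$. The powers $c_j|t|^{-\gamma_j}$ solve it, because \eqref{eq:gamma} gives $(D-2)\gamma_j=1+D\gamma_{j-1}$ and $\kappa c_j^{D-2}=\gamma_jc_{j-1}^D$.

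Let $N=6$, so that $D=2$ and $\kappa=1$. Write $v(t,0)=m\eee^{i\varphi}$ and $\zeta_1=\varphi+\frac\pi2+\vartheta$. The system becomes
\[
\vartheta'=-2m\sin\vartheta-\varphi',\qquad\mu_1'/\mu_1=m\cos\vartheta .
\]
By (A1), the non-decreasing function $\varrho(t):=\sup_{s\leq t}|\varphi'(s)|/(2m(s))$ tends to $0$ as $t\to-\infty$. The solution with $\vartheta(-n)=0$ satisfies $|\vartheta(t)|\leq\arcsin\varrho(t)$ for $t\geq-n$, as long as $\varrho(t)<1$. A subsequential limit as $n\to\infty$ is a solution with $\vartheta\to0$. We then integrate the second equation.
\end{proof}

For $N=5$, the same formal computation with right angles gives $\mu_2'=\kappa\sqrt{\mu_2}$, whose solutions reach zero in finite time. This is why infinite-time pure towers are not expected below dimension six. It is only a heuristic.

\begin{thebibliography}{99}

\bibitem{CN} T. Cazenave and I. Naumkin, \emph{Local existence, global existence, and scattering for the nonlinear Schr\"odinger equation}, Commun. Contemp. Math. 19 (2017).

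\bibitem{dPMW} M. del Pino, M. Musso and J. Wei, \emph{Existence and stability of infinite time bubble towers in the energy critical heat equation}, Anal. PDE 14 (2021).

\bibitem{DM} T. Duyckaerts and F. Merle, \emph{Dynamic of threshold solutions for energy-critical NLS}, Geom. Funct. Anal. 18 (2009).

\bibitem{HK} S. Hwang and K. Kim, \emph{Construction of infinite time bubble tower solutions to critical wave maps equation}, arXiv:2603.01793.

\bibitem{J} J. Jendrej, \emph{Construction of two-bubble solutions for the energy-critical NLS}, Anal. PDE 10 (2017).

\bibitem{JK} J. Jendrej and J. Krieger, \emph{Concentric bubbles concentrating in finite time for the energy critical wave maps equation}, preprint, 2025.

\bibitem{JLX} J. Jendrej, X. Li and G. Xu, \emph{Construction of two-bubble solutions for the energy-critical NLS in dimension 6}, arXiv:2608.16186.

\bibitem{JeKi} U. Jeong and T. Kim, \emph{Classification for the $2$-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in dimension $6$}, arXiv:2609.27683.

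\bibitem{KM} C. Kenig and F. Merle, \emph{Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case}, Invent. Math. 166 (2006).

\bibitem{KV} R. Killip and M. Visan, \emph{The focusing energy-critical nonlinear Schr\"odinger equation in dimensions five and higher}, Amer. J. Math. 132 (2010).

\bibitem{KiMe} K. Kim and F. Merle, \emph{On classification of global dynamics for energy-critical equivariant harmonic map heat flows and radial nonlinear heat equation}, Comm. Pure Appl. Math. (2025).

\bibitem{Ki} T. Kim, \emph{No bubble trees for the $1$-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in low dimensions}, arXiv:2608.22447.

\bibitem{KP} J. Krieger and J. M. Palacios, \emph{Long finite time bubble trees for two co-rotational wave maps}, arXiv:2602.22825.

\bibitem{KST} J. Krieger, W. Schlag and D. Tataru, \emph{Renormalization and blow up for charge one equivariant critical wave maps}, Invent. Math. 171 (2008).

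\bibitem{LZ} D. Li and X. Zhang, \emph{Dynamics for the energy critical nonlinear Schr\"odinger equation in high dimensions}, J. Funct. Anal. 256 (2009).

\bibitem{RS} P. Rapha\"el and J. Szeftel, \emph{Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS}, J. Amer. Math. Soc. 24 (2011).

\bibitem{Y} Y. Yin, \emph{Construction of infinite time bubble tower solutions for energy critical equivariant Schr\"odinger maps}, arXiv:2610.05075.

\end{thebibliography}

\end{document}
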